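# Spectral invariants, thin Floer trajectories and homoclinic points of Hamiltonian diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We apply chain level Floer theory to Poincaré's problem on the generic existence of homoclinic points. We first prove that, for a $C^\infty$-generic Hamiltonian diffeomorphism of $\mathbb{CP}^n$, every hyperbolic periodic point has a transverse homoclinic point. Positive topological entropy is therefore $C^\infty$-generic. We then obtain the same conclusions on a class of manifolds which includes $\mathbb{CP}^n\times T^{2l}$, and a slightly weaker statement when the quantum cohomology is semisimple. The results follow from an inequality showing that homoclinic orbits exist for almost every parameter in explicit one-parameter families. Its proof combines spectral invariants with a thick-thin decomposition of the Floer chain map.

The symplectic manifold is taken to be closed and monotone throughout.

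**Contents**

§1. Introduction and statement of the main results

§2. Preliminaries

*PART I: APPLICATIONS TO HOMOCLINIC POINTS*

§3. The weight of an orbit and the fundamental inequality

§4. Transversality and genericity

*PART II: ANALYSIS OF THE FLOER CHAIN MAP*

§5. Thick and thin trajectories

§6. Proof of the fundamental inequality

## §1. Introduction and statement of the main results

In [Oh], Oh constructed the spectral norm $\gamma$ and showed that it bounds the energy of certain Floer trajectories. He analysed such trajectories by separating the thin ones from the thick ones. We use these ideas for a problem which is not considered there, the creation of homoclinic points by $C^\infty$-small perturbations.

We first recall the problem. Let $\phi\in Ham(M,\omega)$, and let $x$ be a hyperbolic periodic point with orbit $O$ and minimal period $m$. A point $y\notin O$ is *homoclinic to* $O$ if $\phi^j(y)\to O$ as $j\to\pm\infty$. A *transverse homoclinic point* of $x$ is a point $y\ne x$ at which $W^s(x)$ and $W^u(x)$ meet transversally.

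The expectation that every hyperbolic periodic point of a generic conservative map has such a point goes back to Poincaré [Po]. In the $C^1$ topology it was confirmed by Takens [Ta] and Xia [Xi]. In the $C^\infty$ topology it is known for surfaces, by work of Robinson [Ro2] and Pixton [Pi] on the sphere, Oliveira [Ol] on the torus, and Le Calvez–Sambarino [LS] in higher genus. Those proofs rest on the topology of curves in a surface. As far as we know, the $C^\infty$ statement was open for every closed symplectic manifold of dimension at least four.

**Theorem I.** *For every $n\ge1$ there is a $C^\infty$-residual set of $\phi\in Ham(\mathbb{CP}^n)$ for which every hyperbolic periodic point has a transverse homoclinic point.*

**Corollary A.** *A $C^\infty$-open and dense subset of $Ham(\mathbb{CP}^n)$ consists of maps with a horseshoe. These maps have positive topological entropy and exponentially many periodic points.*

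The perturbations that we use are explicit. Choose any smooth function $f\ge0$ on $M$ with $f^{-1}(0)=O$, and put
$$\phi_s=\phi\circ\phi_f^s ,\tag{1.1}$$
where $\phi_f^s$ is the Hamiltonian flow of $f$. Then $O$ is a periodic orbit of every $\phi_s$. Let $I$ be a compact interval of parameters for which it is hyperbolic; any small interval around $0$ will do. Define
$$h(s)=\inf\Big\{\sum_{j\in\mathbb Z}f(\phi_s^j(y))\ \Big|\ y\text{ is homoclinic to }O\text{ for }\phi_s\Big\},\tag{1.2}$$
with $h(s)=\infty$ if there is no such $y$. Let $H^s$ be the Hamiltonian (3.1) generating $\phi_s$, and let $\Gamma_k$ be the maximum over $s\in I$ of the spectral norm of its $k$-th iterate.

**Theorem II.** *Suppose that the closed trajectory through $O$ is contractible. Then*
$$\int_I h(s)\,ds\le 4\liminf_{k\to\infty,\ m|k}\Gamma_k .\tag{1.3}$$
*On $\mathbb{CP}^n$, with lines of area one, the integral is at most $4$. In particular, on $\mathbb{CP}^n$ the map $\phi_s$ has a point homoclinic to $O$ for almost every $s\in I$.*

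Taking $f$ constant away from $O$ gives a connecting lemma.

**Corollary B.** *Let $\phi$ be a Hamiltonian diffeomorphism of $\mathbb{CP}^n$, or a compactly supported one of $\mathbb R^{2n}$ or $T^*T^n$. Let $V$ be a neighborhood of a hyperbolic periodic orbit $O$. There are arbitrarily $C^\infty$-small Hamiltonian diffeomorphisms $g$, supported in $V$ and fixing $O$, such that every point of $O$ has a transverse homoclinic point for $\phi\circ g$.*

The method also works when $\gamma$ is unbounded. Write $QH(M)$ for the quantum cohomology (see §2.2).

**Theorem III.** *Suppose that $c_1(M)$ is divisible by $N\ge2$ in $H^2(M;\mathbb Z)$, and that some $a\in H^j(M;\mathbb Q)$ with $j\not\equiv0\pmod{2N}$ is invertible in $QH(M)$. Then $\int_Ih$ is bounded by a constant depending only on $(M,\omega)$. The conclusions of Theorem I and Corollary A hold for $M$.*

Examples are $\mathbb{CP}^n$, its powers, $\mathbb{CP}^n\times T^{2l}$, and the product of $S^2$ with any surface of positive genus. In each case $a$ is the hyperplane class of the first factor.

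**Theorem IV.** *Suppose that $M$ is simply connected and $QH(M)$ is a direct sum of fields. For $C^\infty$-generic $\phi\in Ham(M,\omega)$, every hyperbolic periodic point has a transverse homoclinic point, with the possible exception of at most $\dim H_*(M;\mathbb Q)$ fixed points.*

This covers complex Grassmannians and quadrics [Ab].

Here is the idea of the proof. As $s$ increases, the action of $O$ stays constant, while the action of any other periodic orbit falls at the rate $\sum f(\phi_s^j(y))$. If all these rates were large, the generators coming from $O$ would separate from the rest of the Floer complex, and the spectral norm forbids this. So there are orbits of arbitrarily long period whose total rate is bounded. They accumulate on a homoclinic orbit.

Several ingredients come from earlier work.

- The level estimates and the thick-thin decomposition follow [Oh].
- Varying actions by a perturbation of one sign is the idea behind Irie's closing lemma [Ir], [AI].
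- Obtaining compactness for almost every parameter from a monotone bounded quantity is Struwe's idea [St].
- Ginzburg and Gürel [GG2] used the quantum product to show that a hyperbolic fixed point in $\mathbb{CP}^n$ forces infinitely many periodic orbits. Theorem III uses it in a similar way. The relation of hyperbolic points to $\gamma(\phi^k)$ is studied in [CGG].

Generic existence of infinitely many periodic points is known on many manifolds [GG1], [BSWX], but those results do not produce homoclinic points. Variational methods and holomorphic curves do produce them for special Hamiltonians, under convexity or growth conditions [CES], [HW], [CS].

We do not prove that homoclinic points are dense in $W^s(x)$, which is the stronger form of Poincaré's prediction. The problem also remains open on general manifolds, for instance on $T^4$.

Section 2 collects the facts we need from Floer theory. Part I deduces all the results above from one statement, Theorem 3.1, which Part II proves. To work with classical transversality only, we assume that $M$ is closed, connected and *monotone*, meaning that $\omega$ is a positive multiple of $c_1$ on $\pi_2(M)$.

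## §2. Preliminaries

*2.1. The Floer complex and its level function*

Let $\Lambda$ be the field of series $\sum a_iT^{r_i}$ with $a_i\in\mathbb Q$ and real $r_i\to+\infty$. Its valuation is denoted by $\operatorname{val}$. We use Hamiltonians of period $k$ in time, which a rescaling turns into Hamiltonians of period one.

Fix a free homotopy class of loops. A *capping* $v$ of a loop $y$ is a disc bounding it or, in a nontrivial class, a cylinder joining it to a reference loop. The action is
$$\mathcal A_K(y,v)=-\int v^*\omega-\int_0^kK(t,y(t))\,dt .$$

For nondegenerate $K$, the complex $CF(K)$ is the $\Lambda$-vector space on the $k$-periodic orbits in the class, each with a chosen capping. The *level* of a chain is
$$\lambda\Big(\sum c_y\,y\Big)=\max_y\big(\mathcal A_K(y)-\operatorname{val}c_y\big).$$
The differential does not raise the level. We write $z=z'+\text{lower}$ when $\lambda(z-z')<\lambda(z')$.

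The complex is $\mathbb Z/2$-graded by the Conley–Zehnder index. If $c_1$ is divisible by $N$, an $N$-th root of $\det TM$ refines this to a $\mathbb Z/2N$-grading.

Let $\sigma:\mathbb R\to[0,1]$ be a monotone cut-off function. The homotopy $K+\sigma(\tau)(K'-K)$ defines a degree-preserving chain map $CF(K)\to CF(K')$. A solution $u$ of the corresponding Floer equation, of energy $E(u)$, lowers the level by
$$\Delta(u)=E(u)+\int_{\mathbb R}\sigma'(\tau)\int_0^k(K'-K)(t,u(\tau,t))\,dt\,d\tau;\tag{2.1}$$
see [Oh, Proposition 2.8].

*2.2. Spectral invariants and boundary depth*

In the contractible class, the homology of $CF(K)$ is identified with $QH(M)=H^*(M;\Lambda)$, compatibly with the chain maps [PSS]. For $\alpha\ne0$, the spectral invariant $\rho(K;\alpha)$ is the least level of a cycle representing $\alpha$. The spectral norm is
$$\gamma(K)=\rho(K;1)+\rho(\overline K;1),$$
where $\overline K$ generates the inverse flow. Both $\rho$ and $\gamma$ are $C^0$-continuous in $K$.

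The triangle inequality [Oh, Theorem 2.11] gives
$$\rho(K';\alpha)-\rho(K;\alpha)\le\rho(\overline K;1)+\rho(K';1).$$
Adding the same inequality with $K$ and $K'$ exchanged, we get, for all nonzero $\alpha,\alpha'$,
$$\big(\rho(K';\alpha)-\rho(K;\alpha)\big)-\big(\rho(K';\alpha')-\rho(K;\alpha')\big)\le\gamma(K)+\gamma(K').\tag{2.2}$$

The *boundary depth* $\beta(K)$ [Us] is the infimum of the numbers $D\geq 0$ such that every boundary $z$ has a primitive of level at most $\lambda(z)+D$. We use the following known results, all in the contractible class.

1. $\beta(K)\le\gamma(K)$ [KS], [Sh].
2. On $\mathbb{CP}^n$ with lines of area one, $\gamma(K)\le1$ for all $K$ [EP].
3. If $QH(M)$ is a direct sum of fields, then $\sup_K\beta(K)<\infty$ [Sh].
4. The boundaries have a level-orthogonal complement in the space of cycles [UZ]. Hence there is a $\Lambda$-linear choice of representing cycles $\alpha\mapsto z_\alpha$ with $\lambda(z_\alpha)=\rho(K;\alpha)$.

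*2.3. The cap action and the rotation of loops*

For $b\in QH(M)$, let $\nu(b)$ be minus the least valuation of its coefficients. Counting Floer trajectories through a cycle dual to $b$ defines a chain map $\mu_b$ in every free homotopy class. It raises the level by at most $\nu(b)$; see [Fl], [PSS], [GG2], [PSSt]. For $a\in H^j(M;\mathbb Q)$, the map $\mu_a$ lowers the degree by $j$ and does not raise the level.

If $ab=1$, then $\mu_b\mu_a$ is homotopic to the identity, by a homotopy raising the level by at most $\nu(b)$. The map $\mu_b$ also commutes with each chain map of §2.1 up to a homotopy. That homotopy counts solutions of the same equation with a moving marked point. So it raises the level by at most $\nu(b)$ whenever $\Delta(u)\ge0$ for all solutions.

Suppose now that $K$ has period one and is regarded as $k$-periodic. Rotate loops by $t\mapsto t+1$, and then restore the almost complex structure by a chain map with $K$ fixed. This gives the operator $R$ of Polterovich–Shelukhin [PS]. By (2.1),
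$$R\,y=\pm\,y(\cdot+1)+\text{lower},\tag{2.3}$$
where the capping is rotated along with the loop. In the contractible class $R$ induces the identity on homology. Indeed, rotation carries the data defining the isomorphism of [PSS] to other such data, and that isomorphism is independent of the data.

## PART I: APPLICATIONS TO HOMOCLINIC POINTS

## §3. The weight of an orbit and the fundamental inequality

Choose a one-periodic Hamiltonian $H$ generating $\phi$ with $H_t=0$ for $t\in[0,\frac12]$. Choose a one-periodic function $\chi\ge0$, supported in $(0,\frac12)$ modulo one, with $\int_0^1\chi=1$. Then $\phi_s$ is generated by
$$H^s=H+s\,\chi(t)f .\tag{3.1}$$

Let $k$ be a multiple of $m$. The *weight* of a $k$-periodic loop is
$$W(y)=\int_0^k\chi(t)f(y(t))\,dt\ \ge0 .$$
Since $f$ is preserved by its own flow, the orbit of $H^s$ through $p\in\operatorname{Fix}\phi_s^k$ has weight $\sum_{j=0}^{k-1}f(\phi_s^j(p))$. Put
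$$h_k(s)=\min\Big\{\sum_{j=0}^{k-1}f(\phi_s^j(p))\ \Big|\ p\in\operatorname{Fix}\phi_s^k\setminus O\Big\},$$
with value $\infty$ if the set is empty.

The points of $O$ are nondegenerate fixed points of $\phi_s^k$ for all $s\in I$. Therefore
$$\mathcal P_k=\{(s,p)\mid s\in I,\ p\in\operatorname{Fix}\phi_s^k\setminus O\}$$
is compact, and $h_k$ is positive and lower semicontinuous.

The following theorem is proved in §6.

**Theorem 3.1 [Fundamental Inequality].**

1. *If the trajectory through $O$ is contractible, then $\int_Ih_k\le4\Gamma_k$.*
2. *Under the hypotheses of Theorem III, $\int_Ih_k\le3\nu(a^{-1})$.*
3. *Under the hypotheses of Theorem IV, fix $D>\sup_K\beta(K)$. Suppose that $I=[-\delta,\delta]$ and*
$$\int_{-\delta}^0h_k>D,\qquad\int_0^\delta h_k>D.\tag{3.2}$$
*Then $O$ is a fixed point. For given $\phi$ and $k$, at most $\dim H_*(M;\mathbb Q)$ hyperbolic fixed points satisfy (3.2), each with its own $f$ and $\delta$.*

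We pass from periodic to homoclinic orbits as follows.

**Lemma 3.2.** *The function $h$ is lower semicontinuous, and $h(s)\le\liminf_kh_k(s)$ for every $s\in I$.*

*Proof.* Since $O$ is hyperbolic and $I$ is compact, $O$ has an open neighborhood $V$ which contains no other full orbit of any $\phi_s$, $s\in I$.

Suppose that $h_{k_i}(s)\to C<\infty$ with $k_i\to\infty$. On an orbit realizing $h_{k_i}(s)$ choose a point $p_i\notin V$. After passing to a subsequence, $p_i\to p\notin V$. For every $l$ we have $2l+1\le k_i$ eventually, and so
$$\sum_{|j|\le l}f(\phi_s^j(p))=\lim_i\sum_{|j|\le l}f(\phi_s^j(p_i))\le C .$$
Hence $f(\phi_s^j(p))\to0$ as $j\to\pm\infty$. Since $f^{-1}(0)=O$ and $M$ is compact, $p$ is homoclinic to $O$, and $h(s)\le C$.

The same argument, applied to homoclinic orbits of $\phi_{s_i}$ with $s_i\to s$, proves lower semicontinuity. ∎

*Proof of Theorem II and of the bound in Theorem III.* Along any sequence of multiples $k\to\infty$ of $m$, Lemma 3.2 and Fatou's lemma give
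$$\int_Ih\le\liminf_k\int_Ih_k.\tag{3.3}$$
Now apply Theorem 3.1 (1) and (2). For $\mathbb{CP}^n$ use §2.2 (2). ∎

**Example 3.3.** Let $x=[1:0:\dots:0]$ be a hyperbolic fixed point of $\phi\in Ham(\mathbb{CP}^n)$, and take $f=1-|z_0|^2/|z|^2$. Then $\phi_f^s$ is a unitary rotation about $x$. Composing $\phi$ with almost any small rotation of this kind creates a homoclinic orbit. If $\phi$ is real analytic, so is the perturbed map.

"Almost every" cannot be replaced by "every". The time-one map of the Euler top on $S^2$ has two saddles, and all their separatrices are heteroclinic.

## §4. Transversality and genericity

We use standard facts of hyperbolic dynamics [KH]. Hyperbolic periodic points and their transverse homoclinic points persist under $C^1$-small perturbations. A transverse homoclinic point produces a horseshoe.

**Lemma 4.1.** *Suppose that $\psi$ has a point homoclinic to the hyperbolic orbit $O$, and let $V$ be a neighborhood of $O$. There are arbitrarily $C^\infty$-small Hamiltonian diffeomorphisms $g$, supported in $V\setminus O$, such that every point of $O$ has a transverse homoclinic point for $\psi\circ g$.*

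*Proof.* Choose $y\in V$ on the homoclinic orbit. The orbit accumulates only on $O$, so a small ball about $y$ meets its closure only at $y$.

Let $E^u$ and $E^s$ be the tangent spaces at $y$ of the unstable and stable manifolds. They are Lagrangian. A small quadratic Hamiltonian, cut off in the ball, gives a map $g$ with $g(y)=y$ and $dg(E^u)$ transverse to $E^s$. For $\psi'=\psi\circ g$ the orbit of $y$ is unchanged, and the two tangent spaces become $E^u$ and $dg^{-1}(E^s)$.

Thus $W^u(x)$ meets $W^s(\psi'^d(x))$ transversally at $y$, for some $x\in O$ and some $d$. Applying the powers of $\psi'^d$ gives a closed cycle of transverse connections. The inclination lemma then gives a transverse homoclinic point of $x$, and its iterates serve for the other points of $O$. ∎

*Proof of Corollary B.* On $\mathbb{CP}^n$, take $f$ constant outside a compact subset of $V$. Theorem II gives arbitrarily small $s$ with $h(s)<\infty$, and Lemma 4.1 applies.

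In the other two cases we may assume that $V$ is bounded. Take a bounded open set containing $\overline V$ and the support of the Hamiltonian. It embeds symplectically in a ball (by action-angle coordinates, in the case of $T^*T^n$), and hence in $\mathbb{CP}^n$ with a rescaled form. Extend $\phi$ by the identity and apply the first case. All points outside the open set remain fixed, so the homoclinic orbits lie inside it. ∎

*Proof of Theorems I and IV, and of genericity in Theorem III.* Put $b=0$ for Theorems I and III, and $b=\dim H_*(M;\mathbb Q)$ for Theorem IV.

For integers $l,j\ge1$, let $S_{l,j}(\phi)$ be the set of $x\in\operatorname{Fix}\phi^l$ at which every eigenvalue $\zeta$ of $d\phi^l(x)$ satisfies $\big|\log|\zeta|\big|\ge1/j$. This set is compact and discrete, hence finite. The condition defining it is closed in $(\phi,x)$. So for $\psi$ near $\phi$, the set $S_{l,j}(\psi)$ consists of continuations of points of $S_{l,j}(\phi)$.

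Let $\mathcal U_{l,j}$ be the set of $\phi$ for which every point of $S_{l,j}(\phi)$, except at most $b$ fixed points, has a transverse homoclinic point. By persistence, $\mathcal U_{l,j}$ is open.

To prove that it is dense, take a small open neighborhood $\mathcal V$ of any $\phi$. Choose $\psi\in\mathcal V$ maximizing the number of continuations of points of $S_{l,j}(\phi)$ that have a transverse homoclinic point. Let $O$ be the orbit of one of the remaining continuations. By maximality, persistence and Lemma 4.1, no map near $\psi$ has a point homoclinic to the continuation of $O$. For the family (1.1) based at $\psi$, we therefore have $h\equiv\infty$ on some interval $[-\delta,\delta]$.

In the cases of Theorems I and III, this contradicts the finiteness of $\int h$. In the case of Theorem IV, (3.3) shows that (3.2) holds for all large multiples $k$ of the period. By Theorem 3.1 (3), the remaining continuations are fixed points, and there are at most $b$ of them. Hence $\psi\in\mathcal U_{l,j}$.

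Any finite set of hyperbolic periodic points lies in a single $S_{l,j}$. So $\bigcap_{l,j}\mathcal U_{l,j}$ is the required residual set. ∎

For Corollary A we also need a hyperbolic point to start from. The next lemma is classical in spirit (compare [Ze], [Ne]), and we include the argument.

**Lemma 4.2.** *The maps having a hyperbolic periodic point are $C^\infty$-dense in $Ham(M,\omega)$.*

*Proof.* Fix $r$. We make finitely many smooth, $C^r$-small perturbations. Let $x$ be a fixed point of $\phi$ [Fl]. After a first perturbation, the eigenvalues of $A=d\phi(x)$ are $\zeta_1^{\pm1},\dots,\zeta_n^{\pm1}$, with no multiplicative relation among $\zeta_1,\dots,\zeta_n$. If $A$ is hyperbolic we are done.

Otherwise use the Birkhoff normal form. In suitable Darboux coordinates, $\phi$ agrees to order $r+1$ at $x$ with $A\circ\phi_P^1$. Here $P$ is a polynomial, without linear part, in the commuting quadratic first integrals of $A$. Cutting off a generating function of the remainder in a small ball, we arrange that $\phi=A\circ\phi_P^1$ near $x$.

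On the central subspace this map has the form $(\vartheta,\mathbf I)\mapsto(\vartheta+\Omega(\mathbf I),\mathbf I)$ in action-angle coordinates. Choose a point $y$ of that subspace close to $x$, with all actions nonzero. Add to $P$ a small linear function of $\mathbf I$, cut off away from the invariant torus through $y$, so that $\Omega(\mathbf I(y))$ becomes rational.

Then $y$ is periodic. The derivative of its return map is the direct sum of a hyperbolic matrix and a shear $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$. Finally, compose with a map supported near $y$ which fixes $y$ and whose derivative is the identity on the first summand and $\operatorname{diag}(e^\epsilon,e^{-\epsilon})$ on the second. This makes $y$ hyperbolic. ∎

*Proof of Corollary A and wrap-up of Theorem III.* The maps with a hyperbolic periodic point form an open set, which is dense by Lemma 4.2. Inside it, the maps with a transverse homoclinic point form an open set, which is dense by the preceding proof. ∎

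## PART II: ANALYSIS OF THE FLOER CHAIN MAP

## §5. Thick and thin trajectories

Fix a multiple $k$ of $m$. Let $x_1,\dots,x_m$ be the $k$-periodic orbits of $H^s$ through the points of $O$. Since $f$ and $df$ vanish on $O$, these loops and their actions do not depend on $s$. They are nondegenerate, and rotation of loops permutes them cyclically. So they lie in one free homotopy class, in which we work, and they all have the same degree. We call it the *degree of* $O$.

Because $\mathcal P_k$ is compact, we can choose thin, disjoint, closed tubes around the graphs of the $x_i$ in $\mathbb R/k\mathbb Z\times M$ which meet the graph of no other $k$-periodic orbit of any $H^s$, $s\in I$. We take their union invariant under $t\mapsto t+1$.

**Definition 5.1.** An *admissible perturbation* of $H^s$ is a one-periodic Hamiltonian $K^s=H^s+F$, nondegenerate as a $k$-periodic Hamiltonian, where $F$ is $C^\infty$-small and vanishes on the tubes.

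Such perturbations exist with $F$ arbitrarily small. Take a generic small perturbation [Ro1], and multiply it by a cut-off function which is zero on the tubes and one near all other $k$-periodic orbits.

Let $\pi$ be the projection of $CF(K^s)$ onto the span of $x_1,\dots,x_m$ along the other generators. We give the $x_i$ the same cappings for all $s$. All almost complex structures will be generic and close to a fixed $J_0$.

Fix a continuous function $\theta$ on $I$ with $0<\theta<h_k$. Since $h_k$ is positive and lower semicontinuous, the integrals of such functions approximate that of $h_k$ from below.

**Lemma 5.2.** *There is $e>0$ with the following property. Let $s\in I$, and let $u$ solve a Floer equation, possibly $\tau$-dependent, whose data are $e$-close to $(H^s,J_0)$ in a fixed metric for the uniform $C^\infty$ topology. If $E(u)<e$, then one of the following holds:*

1. *the graphs of all the loops $u(\tau,\cdot)$ lie in one tube;*
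2. *$W(u(\tau,\cdot))>\theta(s)+e$ for every $\tau$.*

*Proof.* We claim that for small $e$, each loop $u(\tau,\cdot)$ either lies in the interior of a tube, or misses all the tubes and has weight greater than $\theta(s)+e$. These conditions are open and mutually exclusive. Since $\mathbb R$ is connected, the claim implies the lemma.

Suppose that the claim fails for a sequence with $e\to0$. Translate so that it fails at $\tau=0$, and assume that $s\to s_\infty$. The energies tend to zero, so the $\epsilon$-regularity theorem excludes bubbling. A subsequence converges in $C^\infty_{loc}$ to a solution of zero energy, that is, to a $k$-periodic orbit of $H^{s_\infty}$.

This orbit is either some $x_i$, or it misses the tubes and has weight at least $h_k(s_\infty)>\theta(s_\infty)$. In both cases the claim holds far out in the subsequence, a contradiction. ∎

**Proposition 5.3.** *Let $s<s'$ in $I$ be sufficiently close, and let $K^s,K^{s'}$ be admissible perturbations which are sufficiently small in terms of $s'-s$. Then the chain map $CF(K^s)\to CF(K^{s'})$ has the form*
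$$\iota\circ\pi+r,\qquad \iota(x_i)=\pm x_i,\qquad\lambda(rz)\le\lambda(z)-\theta(s)(s'-s).\tag{5.1}$$
*Moreover, every solution $u$ of its defining equation has $\Delta(u)\ge0$.*

*Proof.* Take $s'-s$ so small that Lemma 5.2 applies and $(s'-s)\max\theta<e/2$. We achieve transversality for solutions leaving the tubes by a small perturbation of the homotopy, supported outside the tubes and in a compact range of $\tau$. By (2.1),
$$\Delta(u)=E(u)+(s'-s)\int_{\mathbb R}\sigma'(\tau)\,W(u(\tau,\cdot))\,d\tau+\varepsilon(u).\tag{5.2}$$
The error $\varepsilon(u)$ comes from the perturbations, and it vanishes if $u$ stays in a tube. We take the perturbations so small that $|\varepsilon(u)|<\min\{e/2,\ e(s'-s)\}$ for all $u$. There are three cases.

*Thick solutions.* If $E(u)\ge e$, then $\Delta(u)>e/2>\theta(s)(s'-s)$.

*Thin solutions away from $O$.* In case (2) of Lemma 5.2,
$$\Delta(u)\ge(\theta(s)+e)(s'-s)-|\varepsilon(u)|>\theta(s)(s'-s).$$

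*Thin solutions in a tube.* Both ends of $u$ equal $x_i$, and $u$ is homotopic relative to its ends to the trivial cylinder. The action of $x_i$ does not depend on $s$, so $\Delta(u)=0$. By (5.2), $E(u)=0$, and hence $u(\tau,t)=x_i(t)$.

This trivial cylinder is indeed a solution, because $df=0$ on $O$. Its linearized operator is close to the translation invariant operator at the nondegenerate orbit $x_i$, which is invertible. So the cylinder is regular of index zero and counts as $\pm1$.

The third case gives $\iota\circ\pi$, and the first two give $r$. ∎

**Definition 5.4.** A chain $z\ne0$ is *anchored* if $\lambda(\pi z)=\lambda(z)$.

**Proposition 5.5.** *Let $[c,d]\subset I$ and $L<\int_c^d\theta$. For all sufficiently small admissible perturbations $K^c,K^d$, there is a composition $\kappa:CF(K^c)\to CF(K^d)$ of chain maps as in Proposition 5.3 with the following properties.*

1. *$\kappa$ does not raise the level.*
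2. *If $z$ is anchored, then $\kappa z=\iota\pi z+\text{lower}$, for some $\iota$ with $\iota(x_i)=\pm x_i$. In particular $\kappa z$ is anchored, and has the same level as $z$.*
3. *If $\kappa z$ is not anchored, then $\lambda(\kappa z)\le\lambda(z)-L$.*

*In particular, $\kappa$ lowers by at least $L$ the level of every homogeneous chain whose degree is not the degree of $O$.*

*Proof.* Choose a partition $c=s_0<\dots<s_q=d$ fine enough for Proposition 5.3, and such that the numbers $\ell_j=\theta(s_j)(s_{j+1}-s_j)$ have sum greater than $L$. Then choose the perturbations at the partition points. Let $\kappa$ be the composite of the resulting maps, and let $z_j$ be the image of $z$ after $j$ steps.

Statement (1) is clear from (5.1). For the others, (5.1) gives an alternative at each step.

- If $\lambda(\pi z_j)>\lambda(z_j)-\ell_j$, then $z_{j+1}=\iota\pi z_j+\text{lower}$, and $z_{j+1}$ is anchored.
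- Otherwise $\lambda(z_{j+1})\le\lambda(z_j)-\ell_j$.

An anchored chain always falls under the first case. This proves (2). It also shows that once the first case occurs, all later images are anchored. So if $\kappa z$ is not anchored, the second case occurs at every step, which proves (3).

Finally, $\pi\kappa z=0$ if $z$ is homogeneous of a degree other than that of $O$. ∎

When several intervals are used at once, we first fix all the partitions and then choose the perturbations.

## §6. Proof of the fundamental inequality

Write $I=[s_-,s_+]$.

*6.1. Cycles anchored at $O$*

**Lemma 6.1.** *Assume that the trajectory through $O$ is contractible. Let $c\in I$, and let $\beta(K^c)<D<L$. Suppose that*
$$\kappa^-:CF(K^{s_-})\to CF(K^c),\qquad\kappa^+:CF(K^c)\to CF(K^{s_+})$$
*both satisfy Proposition 5.5 with constant $L$. Then the following hold in $CF(K^c)$:*

1. *for each $i$ there is a cycle $z_i=x_i+\text{lower}$;*
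2. *no boundary is anchored;*
3. *$m=1$.*

*Proof.* (1) Put $z=\kappa^-x_i=\pm x_i+\text{lower}$. The chain $\partial x_i$ has parity opposite to that of $O$. Hence $\partial z=\kappa^-\partial x_i$ has level at most $\lambda(x_i)-L$. It therefore has a primitive $z'$ of level at most $\lambda(x_i)-L+D<\lambda(x_i)$. Take $z_i=\pm(z-z')$.

(2) Suppose that $z$ is an anchored boundary. Its component with the parity of $O$ is again an anchored boundary, so we may assume that $z$ has this parity. Write $z=\partial z'$, where $z'$ has the opposite parity and $\lambda(z')\le\lambda(z)+D$. Then
$$\lambda(z)=\lambda(\kappa^+z)=\lambda(\partial\kappa^+z')\le\lambda(z')-L\le\lambda(z)+D-L,$$
which is impossible.

(3) The chain $Rz_1-z_1$ is a boundary, since $R$ induces the identity on homology. If $m\ge2$, then $x_1(\cdot+1)$ is a different orbit $x_i$. By (2.3) this boundary is then anchored, contradicting (2). ∎

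*6.2. Proof of Theorem 3.1 (1)*

Suppose that $\int_Ih_k>4\Gamma_k$. Choose $D>\Gamma_k$, the function $\theta$, and points $c<d$ of $I$ such that
$$\int_{s_-}^c\theta>D,\qquad\int_c^d\theta>2D,\qquad\int_d^{s_+}\theta>D.$$
Proposition 5.5 gives maps $\kappa^-,\kappa,\kappa^+$ over these three intervals, with constants greater than $D$, $2D$ and $D$ respectively. We take the perturbations so small that $\gamma(K^c)$ and $\gamma(K^d)$ are less than $D$. By §2.2 (1), Lemma 6.1 applies both at $c$ and at $d$. In particular $m=1$.

Let $\alpha$ be the class of the cycle $z_1\in CF(K^c)$. The cycle $\kappa z_1$ is anchored and has level $\lambda(x_1)$. If a homologous cycle had lower level, their difference would be an anchored boundary in $CF(K^d)$. Hence $\alpha\ne0$ and
$$\rho(K^d;\alpha)=\lambda(x_1)\ge\rho(K^c;\alpha).\tag{6.1}$$

On the other hand, $\pi$ has rank one and $\dim QH(M)\ge2$. Using the linear representatives of §2.2 (4) in $CF(K^c)$, we find $\alpha'\ne0$ with $\pi\kappa z_{\alpha'}=0$. Proposition 5.5 (3) gives
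$$\rho(K^d;\alpha')<\rho(K^c;\alpha')-2D.\tag{6.2}$$
Together, (6.1), (6.2) and (2.2) yield $2D<\gamma(K^c)+\gamma(K^d)<2D$, a contradiction. ∎

*6.3. Proof of Theorem 3.1 (2)*

Put $b=a^{-1}$, and suppose that $\int_Ih_k>3\nu(b)$. Note that $\nu(b)\ge0$, since $ab=1$. Divide $I$ into three intervals and choose maps $\kappa^-,\kappa,\kappa^+$ over them, all with the same constant $L>\nu(b)$.

By §2.3 and the last assertion of Proposition 5.3, the map $\kappa$ is homotopic to $\kappa\mu_b\mu_a$, and then to $\mu_b\kappa\mu_a$. Thus
$$\kappa=\mu_b\,\kappa\,\mu_a+\partial P+P\partial,$$
where $P$ reverses parity and raises the level by at most $\nu(b)$. Apply this identity to $\kappa^-x_1$ and compose with $\kappa^+$:
$$\kappa^+\kappa\kappa^-x_1=\kappa^+\mu_b\,\kappa(\mu_a\kappa^-x_1)+\partial\,\kappa^+(P\kappa^-x_1)+\kappa^+P\,\kappa^-(\partial x_1).\tag{6.3}$$

None of the three chains in parentheses has the degree of $O$. For the first this is because $j\not\equiv0\pmod{2N}$, and for the other two it is because of parity. By Proposition 5.5, each term on the right of (6.3) has level at most $\lambda(x_1)+\nu(b)-L<\lambda(x_1)$. But the left side has level $\lambda(x_1)$, by Proposition 5.5 (2). This is a contradiction. ∎

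*6.4. Proof of Theorem 3.1 (3)*

By (3.2), Lemma 6.1 applies with $c=0$. So $O$ is a fixed point.

Now let $p_1,\dots,p_l$ be distinct hyperbolic fixed points satisfying (3.2), with $k$-periodic orbits $y_1,\dots,y_l$. Their families (3.1) all pass through the same Hamiltonian $H$ at $s=0$. Choose a single small admissible perturbation $K$ of $H$ which vanishes on the tubes of all the $y_i$.

Apply Lemma 6.1 to each family. We obtain cycles $z_i=y_i+\text{lower}$ in $CF(K)$, and no boundary is anchored at any $y_i$. A nontrivial combination $\sum c_iz_i$ is anchored at each $y_i$ for which $\lambda(c_iy_i)$ is maximal, so it is not a boundary. The classes $[z_i]$ are therefore linearly independent, and $l\le\dim H_*(M;\mathbb Q)$. ∎
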